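\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gnh}{G_{n,1/2}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tG}{\widetilde G}
\newcommand{\tXi}{\widetilde\Xi}
\newcommand{\bl}{\bar\lambda}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dto}{\overset{\mathrm d}{\to}}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\bad}{bad}
\DeclareMathOperator{\Po}{Po}

\begin{document}
\title{What is the chromatic number of a random graph?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The distribution of the chromatic number of $\Gnh$ has width at most $\sqrt n$, but the known explicit estimates locate it only to within $n^{0.99}$ or more. Heckel and Riordan asked for a full result: explicit functions $f$ and $g$ such that $(\chi(\Gnh)-f(n))/g(n)$ has a limiting distribution. No candidate for $f$ was known.

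We obtain such a result, with a Gaussian limit, for a set of $n$ of logarithmic density $9/10$. For these $n$ the chromatic number is therefore located to within its own random fluctuations. The function $f$ is a first moment threshold in which the entropy of the largest colour classes is replaced by the Bethe free energy of matchings in a random hypergraph.
\end{abstract}

\section{Introduction}

The \emph{chromatic number} $\chi(G)$ of a graph $G$ is the least number of classes in a partition of its vertices into independent sets. We study it for $\Gnh$, the uniformly random graph on $n$ labelled vertices. We first recall what is known about the location and the width of its distribution, and then state our results. Logarithms are natural unless a base is shown, and \emph{whp} means with probability tending to $1$.

\subsection{Past results and questions}

Grimmett and McDiarmid~\cite{GM} found the order of $\chi(\Gnh)$, and Bollob\'as~\cite{Bol} proved that whp it is $(1+o(1))n/(2\log_2n)$. After improvements in~\cite{McD,PS,FKM}, Heckel~\cite{H18} determined it up to $o(n/\log^2n)$.

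Finer results depend on the largest independent sets. Let $\mu_i(N)=\binom Ni2^{-\binom i2}$ and $\mu_i=\mu_i(n)$, and define $\alpha$, $a$ and $\theta$ by
\[
 \alpha=\bigl\lfloor 2\log_2n-2\log_2\log_2n+2\log_2(e/2)+1\bigr\rfloor,\qquad a=\alpha-1,\qquad \mu_\alpha=n^\theta .
\]
Up to $o(1)$, the exponent $\theta$ is the fractional part of the number being rounded. It thus runs repeatedly through $[0,1]$, almost linearly in $\log n$.

A colouring is \emph{$b$-bounded} if no class has more than $b$ vertices. Heckel and Panagiotou~\cite{HP} proved that if $\mu_a>n^{1.1}$, which is essentially the condition $\theta>0.1$, then whp the $a$-bounded chromatic number is within $O(n^{0.99})$ of its first moment threshold. This locates $\chi(\Gnh)$ up to $O(n^{0.99}+\mu_\alpha)$.

The distribution is far narrower than this. Shamir and Spencer~\cite{SS} showed that its width is $O(\sqrt n)$, and Alon gained a factor $\log n$ (see~\cite{Scott}). Heckel~\cite{H21} gave the first non-trivial lower bound, and Heckel and Riordan~\cite{HR} showed that the width is $n^{1/2-o(1)}$ for infinitely many $n$. The Zigzag Conjecture of Bollob\'as, Heckel, Morris, Panagiotou, Riordan and Smith (see~\cite{HR}) predicts the width $n^{\max(\theta,1-\theta)/2+o(1)}$, and Heckel and Riordan conjectured a Gaussian limit. For very dense random graphs, in which colour classes have bounded size, Gaussian limits were obtained by Yan~\cite{Yan1,Yan2}.

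These conjectures say nothing about where the distribution lies. Heckel and Riordan end their paper with the problem of finding \emph{explicit} $f$ and $g$ for which $(\chi(\Gnh)-f)/g$ converges in distribution. They regard finding $f$ as the much harder part, and make no conjecture about it. This is the problem we address.

\subsection{Main results}

Let $c_0=2/\log2$ and $d_i=i!\,2^{\binom i2}$. As in~\cite{HR}, the logarithm of the expected number of $b$-bounded partitions of $G_{N,1/2}$ into $k$ independent sets is approximated by
\begin{equation}\label{L}
 L(N,k,b)=\max\Bigl\{N\log N-N+k-\sum_{i=1}^bn_i\log(n_id_i)\Bigr\}.
\end{equation}
The maximum is over real $n_i\ge0$ with $\sum n_i=k$ and $\sum in_i=N$. Let $k^*$ be the root of $L(n,k,a)=0$ with $a-3\le n/k\le a-1$, and let $t_a$ be the value of $n_a$ in the corresponding maximizer. The width will be
\[
 g(n)=\frac{\sqrt{(1-\theta)^2\mu_\alpha\log^2n+t_a^2/\mu_a}}{c_0\log^2n}=n^{\max(\theta,1-\theta)/2+o(1)} .
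\]
We start with the range in which the centre has its simplest form.

\begin{theorem}\label{simple}
Fix $\delta>0$, and let $n\to\infty$ with $\frac13+\delta\le\theta\le\frac23-\delta$. Let $k'$ be the root near $k^*$ of
\[
 L\bigl(\lfloor n-\alpha\mu_\alpha\rfloor,k',a\bigr)=\frac{t_a^2}{2\mu_a}.
\]
Then $\bigl(\chi(\Gnh)-\mu_\alpha-k'\bigr)/g(n)\dto N(0,1)$.
\end{theorem}

With $0$ on the right, $\mu_\alpha+k'$ would be the prediction obtained by using all independent $\alpha$-sets and applying the first moment method to the other vertices. The true centre exceeds this prediction by $n^{1-\theta+o(1)}$, which is much more than $g(n)$.

In general, further corrections are needed. Given $b$, $N$ and $\lambda>0$, put $\Delta=b\mu_b(N)/N$. Consider a law $\nu$ on $[0,1]$ such that, for independent $x_{ij}$ with law $\nu$,
\begin{equation}\label{RDE}
 \frac1{1+S}\ \text{ has law }\nu,\qquad\text{where}\quad S=\lambda\sum_{i=1}^{\Po(\Delta)}x_{i,1}\cdots x_{i,b-1}.
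\end{equation}
Such a law exists by Schauder's theorem. Define the \emph{Bethe free energy} (see~\cite{MM})
\[
 B_b(N,\lambda)=N\,\E\log(1+S)-(b-1)\mu_b(N)\,\E\log(1+\lambda x_{1,1}\cdots x_{1,b}).
\]
Our proof works with any choice of solution $\nu$. Next, set
\[
 (b,N_0,t^*,m_0)=\begin{cases}(a,\ \lfloor n-\alpha\mu_\alpha\rfloor,\ t_a,\ \mu_\alpha)&\text{if }\theta<2/3,\\ (\alpha,\ n,\ \mu_\alpha,\ 0)&\text{if }\theta>2/3,\end{cases}
\]
and let $\ell(t)=\ell_{N,k}(t)=L(N-bt,k-t,b-1)$. Put $\lambda^*=\exp\ell'_{n,k^*}(t^*)$, $I=[\lambda^*/2,2\lambda^*]$ and $T=\{t:|t-t^*|\le t^*/\sqrt{\log n}\}$, and define
\[
 \Lambda_N(k)=\sup_{\lambda\in I}\ \min_{t\in T}\ \bigl\{B_b(N,\lambda)-t\log\lambda+\ell_{N,k}(t)\bigr\}.
\]
We shall see that $\Lambda_{N_0}$ has a unique root $k_0$ with $|k_0-k^*|\le n/\log^4n$. Let $f(n)=m_0+k_0$.

\begin{theorem}\label{main}
Fix $\delta>0$, and let $n\to\infty$ with $0.1\le\theta\le1-\delta$ and $|\theta-\frac23|\ge\delta$. Then
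\[
 \frac{\chi(\Gnh)-f(n)}{g(n)}\dto N(0,1).
\]
\end{theorem}

Letting $\delta\to0$ slowly, we obtain the limit law on a set of integers of logarithmic density $9/10$. On this set the theorem contains the predictions of~\cite{HR} for the width and the shape of the distribution, but its main point is the formula for $f$. We do not determine the centre for the remaining $n$; these are discussed in \S\ref{s:rest}.

The paper is organized as follows. In \S\ref{s:prelim} we outline the proof and collect the tools. The case $\theta>2/3$ is treated in \S\ref{s:high}. The case $\theta<2/3$, including Theorem~\ref{simple}, is harder and occupies \S\ref{s:match} and \S\ref{s:low}.

\section{Outline and preliminaries}\label{s:prelim}

\subsection{Proof outline}

A \emph{packing} is a family of disjoint vertex sets, called its classes. A \emph{matching} is a packing of independent $b$-sets. Let $N_t$ be the number of matchings with $t$ classes. If the rest of the graph knew nothing about the matchings, we would expect $N_te^{\ell(t)}$ colourings with $t$ classes of size $b$ and $k-t$ smaller classes. We show that colourings appear essentially when this \emph{random} quantity exceeds $1$ for some $t$. One direction follows from Harris's inequality.

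In the other direction, a second moment argument gives colourings with small probability. As in Frieze~\cite{Frieze}, we then amplify this probability by concentration. The usual inequalities lose $\sqrt n$, which we cannot afford. Instead, following an idea of Talagrand for spin glasses~\cite{Tal}, we bound gradients by the overlap of two random colourings. For $\theta<2/3$ even this is too weak, because two colourings share many classes of size $a$. We therefore study the \emph{ratio} of the number of colourings to the number of matchings, in whose gradient the shared classes cancel.

Finally we count the matchings. For this we use the interpolation of Guerra, Franz and Leone~\cite{Guerra,FL}, with a cavity argument to control its error. Independent sets are inserted by planting, as in~\cite{HR}.

We assume the hypotheses of Theorem~\ref{main} throughout. Passing to a subsequence, we may assume that $\theta$ converges. The letter $c$ denotes a positive constant that may change from one occurrence to the next. A quantity is \emph{negligible} if it is $O(n^{-c}g(n))$. We fix $\eta=\min(\delta,0.1)/100$, and then a sufficiently small $\eps>0$. The constants $c$ in \S\ref{s:match} do not depend on $\eps$. We use freely that $2^\alpha=\Theta(n^2/\log^2n)$ and $\mu_{i-1}/\mu_i\sim i2^{i-1}/n$ for $i\le\alpha$. In particular $\mu_a=n^{1+\theta+o(1)}$ and $\mu_{a-1}=n^{2+\theta+o(1)}$. The standard probabilistic inequalities that we use can be found in~\cite{BLM,JLR}.

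\subsection{Profiles}

By Stirling's formula, the expected number of colourings with an integer profile $(n_i)$ is the exponential of the expression in \eqref{L}, up to a factor $e^{O(\log^2n)}$. There are $e^{O(\log^2n)}$ profiles.

Consider $L(N,k,b')$ with $b'\in\{a-1,a\}$, $N=\Theta(n)$ and $b'-N/k=\Theta(1)$. It is shown in~\cite[\S3.1]{HR} that the maximizer has the form $n_i=zy^i/d_i$ with $y=\Theta(\alpha2^\alpha)$. We use this formula to define $n_i$ for $i>b'$ as well. Since $n_{i-1}/n_i=i2^{i-1}/y$, we have $n_i=\Theta(k)$ for $i=\alpha+O(1)$ and $n_{\alpha-j}=O(k2^{-j^2/3})$. The class size thus has variance $\Theta(1)$.

For integers $N$ and $k$, round $n_i$ down for $i\le b'-2$, and adjust the last two entries to meet the constraints. This \emph{rounded profile} attains $L$ up to $O(\log^4n)$. We write $W(t)=e^{\ell(t)+O(\log^4n)}$ for the expected number of colourings with the rounded profile belonging to $\ell(t)$.

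The Lagrange multipliers give $\partial_NL=\log(N/y)$ and $\partial_kL=-\log z$, and so
\begin{equation}\label{der}
 \partial_kL\sim c_0\log^2n,\qquad (i\partial_N+\partial_k)L=\log\frac{N^i}{d_in_i}.
\end{equation}
For $i=\alpha+O(1)$, changing $N$ and $k$ by at most $D=o(n/\log^2n)$ changes the last expression by $O(D\log^2n/n)$. Also, $L=N\log(N/e)-k\log(k/e)+k\phi(N/k)$, where $-1/\phi''$ is the variance of the class size. Hence $\ell''(t)=b^2/(N-bt)+O(1/k)>0$, and $\ell$ is convex on $T$.

Substituting the maximizer in \eqref{L} gives $L(n,k,a)=(\theta+a-n/k-c_0+o(1))k\log n$. Thus $k^*$ exists, and at $k=k^*$ the proportion of classes of size $a-j$ tends to
\[
 p_j=w^j2^{-\binom j2}/Q(w)\qquad(j\ge0).
\]
Here $Q(w)$ is the normalizing sum, and $w$ is chosen so that the mean $m(w)$ of this distribution is $c_0-\theta$. Put $\zeta=-c_0\log(1-p_0)$, so that $(1-p_0)^\alpha=n^{-\zeta+o(1)}$. For $0<\tau\le1$, let $u(\tau)$ be the maximum of $\sum jq_j$ subject to $0\le q_j\le p_j$ and $\sum q_j=\tau$. The last assertion below is a form of the condition on partial colourings in~\cite{HP}.

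\begin{lemma}\label{profile}
We have $\zeta\le\theta-0.017$, and $\zeta\le0.224$ if $\theta\le2/3$. Moreover, for $0<\tau<1$,
\begin{equation}\label{partial}
 \theta\tau+u(\tau)+c_0\tau(\log\tau-1)<0 .
\end{equation}
\end{lemma}
\begin{proof}
Both $Q$ and $m$ are increasing. Summing the series gives the following table, which proves the bounds on $\zeta$.
\[
\begin{array}{c|c|c|l}
 w&Q(w)&m(w)&\text{consequence}\\ \hline
 4.5&35.49\ldots&2.682\ldots&\zeta<0.083\text{ if }\theta\le0.2\\
 4&26.13\ldots&2.518\ldots&\zeta<0.113\text{ if }\theta\le0.36\\
 3&13.40\ldots&2.127\ldots&\zeta<0.224\text{ if }\theta\le0.75\\
 2&6.28\ldots&1.618\ldots&\zeta<0.501\text{ if }\theta\le1
\end{array}
\]
The left side of \eqref{partial} is convex between consecutive points $\tau_j=\sum_{i\ge j}p_i$. At $\tau_j$ it equals $\tau_j\psi_j$, where $\psi_j=\theta+j+m(w2^{-j})-c_0+c_0\log\tau_j$. As $\psi_0=0$, it suffices to show that $\psi_j$ is strictly decreasing. Let $w'=w2^{-j}$ and $p'=1/Q(w')$. Then $m(w')=(1-p')(1+m(w'/2))$, so
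\[
 \psi_{j+1}-\psi_j=p'\bigl(1+m(w'/2)\bigr)+c_0\log(1-p').
\]
Since $c_0p_0\le\zeta\le\theta$, we have $1+m(w'/2)\le1+m(w/2)=(c_0-\theta)/(1-p_0)\le c_0$. So the difference is negative.
\end{proof}

The \emph{deficit} of a class $C$ is $\alpha-|C|$. Take $N\sim n$, $t\in T$ and $N/k=n/k^*+o(1)$. We call a partition of $N$ vertices into $k$ classes \emph{regular} if it has $t$ classes of size $b$ and its other classes have the rounded profile belonging to $\ell(t)$. In a regular partition, the proportion of classes of size $a-j$ tends to $p_j$. Moreover, any $m$ classes have total deficit $O(m\sqrt{\log(ek/m)})$.

\subsection{Overlaps}

For a packing $\pi$, let $E(\pi)$ be the set of pairs of vertices lying in a common class, and put $\ov(\pi,\pi')=|E(\pi)\cap E(\pi')|$. As in~\cite{H18,HP}, we split overlaps into \emph{blocks}: intersections, of size at least $2$, of a class of $\pi$ with a class of $\pi'$. A block is \emph{big} if it has at least $(1-\eps)\alpha$ vertices. Let $\beta=2e^{1/\alpha^2}$.

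\begin{lemma}\label{far}
Let $\pi$ be a packing with $j$ classes, each of size at most $\alpha$, and let $k\sim k^*$. Let $P$ be a uniformly random packing in a set $U$, with prescribed class sizes at most $b'\le\alpha$.

\textup{(i)} If $|U|\ge n^{1-\eps/2}$, then $\E[\beta^{\ov(P,\pi)};\text{no big block}]\le\exp(n^{2\eps})$.

\textup{(ii)} If $|U|\ge\varrho n$ with $\varrho\ge1/2$, and $b'\ge a-1$, then
\[
 \E[\beta^{\ov(P,\pi)};\text{at most $\eta k$ big blocks}]\le\exp\Bigl(n^{2\eps}+\frac{n^{2+o(1)}}{\mu_{b'}(\varrho-2\eta)^\alpha}\Bigr).
\]

\textup{(iii)} Let $|U|\ge n/2$ and $i\in\{a,\alpha\}$. Summing over the $i$-subsets $A$ of $U$ that contain a pair of $E(\pi)$ but lie in no class of $\pi$,
\[
 \sum_A2^{\ov(A,\pi)-\binom i2}\le jn^{o(1)}\bigl(\mu_i(|U|)/n^2+1/n\bigr).
\]
\end{lemma}
\begin{proof}
We sum over the possible families of blocks. A block of size $r$ is specified by two classes, in at most $n^2$ ways, and by its vertices, in at most $\binom\alpha r$ ways. Given disjoint blocks with $v$ vertices in all occur with probability at most $\prod(\alpha)_r/(|U|)_v$, where $(x)_v$ is the falling factorial. As $(x)_v\ge(x/e)^v$, the expectation in (i) is at most
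\[
 \exp\sum_{2\le r<(1-\eps)\alpha}n^2\Bigl(\frac{e\alpha^2\beta^{(r-1)/2}}{|U|}\Bigr)^r.
\]
The term $r=2$ is at most $n^{\eps+o(1)}$. The bracket is at most $n^{-\eps/2+o(1)}$ for all $r$, and at most $n^{-1+\eps/2+o(1)}$ for bounded $r$. So every other term is at most $1$.

In (ii) the big blocks contain at most $2\eta n$ vertices. Placing these first, we obtain the additional factor
\[
 \exp\sum_{(1-\eps)\alpha\le r\le b'}\frac{en^2\binom\alpha r^2d_r}{((\varrho-2\eta)n)^r}.
\]
The last term dominates this sum, and has the stated size.

In (iii), apply the argument for (i) to a single random class. The sets with no big block contribute at most $\mu_i(|U|)(\exp(jn^{-2+o(1)})-1)$. Those with a big block of size $r<i$ contribute at most $j\binom\alpha rn^{i-r}2^{-r(i-r)}$, and these terms sum to $jn^{-1+o(1)}$.
\end{proof}

\begin{lemma}\label{near}
Let $\pi$ be a regular partition. Summing over the regular partitions $\pi'$ of the same set, into the same number $k$ of classes, that have at least $\eta k$ big blocks with $\pi$,
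\[
 \sum_{\pi'}2^{-|E(\pi')\setminus E(\pi)|}\le\exp(n^{5\eps}).
\]
\end{lemma}
\begin{proof}
The big blocks pair $k-m$ classes of $\pi$ with $k-m$ classes of $\pi'$, where $m\le(1-\eta)k$. Let $D$ and $D'$ be the total deficits of the unpaired classes of $\pi$ and $\pi'$. In passing from $\pi$ to $\pi'$, suppose that $x$ vertices leave paired classes and $y$ vertices enter them. Then $y=x-D+D'$.

Fix the unpaired classes of $\pi$. There are at most $n^x/x!$ choices for the vertices that leave, and then at most $\binom{x+m\alpha}{y}\le2^xe^m\alpha^y$ for those that enter. Each of the latter has at most $k$ destinations and creates at least $(1-\eps)\alpha$ new pairs. Note that $\alpha k2^{-(1-\eps)\alpha}\le n^{-1+3\eps}$.

The unpaired classes of $\pi'$ partition a given set of $v=m\alpha-D'$ vertices and form no big block. Enlarge this set to size $v'=\max(v,\lceil n^{1-\eps/2}\rceil)$. There are at most $2^{m+D'}$ sequences of class sizes, and $n^i/d_i\le2n^{\theta+\alpha-i}$. By Lemma~\ref{far}(i), these classes contribute at most
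\[
 \frac{2^{m+D'}}{m!}\,\frac{(v')_v}{n^v}\,2^mn^{\theta m+D'}\exp(n^{2\eps}).
\]
Multiply these bounds and sum over $x$. The contribution of given $(m,D,D')$ is at most $\exp(n^{4\eps})$ times
\begin{equation}\label{term}
 \binom km\frac{(4e)^m}{m!}\,n^{\theta m+D+4\eps D'}\,\frac{(v')_v}{n^v}.
\end{equation}
For $m\ge1$, the logarithm of \eqref{term} divided by $m$ is at most
\[
 O\bigl(\log n\sqrt{\log(ek/m)}\bigr)-\tfrac\alpha2\min\bigl\{\log(k/2m),\tfrac\eps3\log n\bigr\}
\]
when $m\le k/2$. This is negative if $m\le\eta_0k$, for a small absolute constant $\eta_0$.

If instead $m=\tau k$ with $\eta_0\le\tau\le1-\eta$, then $D\le(\tau+u(\tau)+o(1))k$ and $v\sim\tau n\sim c_0\tau k\log n$. So the logarithm of \eqref{term} divided by $k\log n$ is at most the left side of \eqref{partial} plus $O(\eps)$. This is negative for small $\eps$, by compactness. Thus \eqref{term} is at most $1$ in all cases.
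\end{proof}

\subsection{Two concentration lemmas}

The first lemma amplifies a second moment bound. Its loss depends on the overlap, rather than on $n$.

\begin{lemma}\label{sprinkle}
Let $J,J'$ be independent random sets of pairs in $[n]$ with a common law $\nu$. Let $\xi\le1/2$, $K\ge\log n$ and $\omega\ge1$, and suppose that
\[
 \E(1-\xi)^{-|J\cap J'|}\le e^K,\qquad \E\bigl[(1-\xi)^{-|J\cap J'|};|J\cap J'|>\omega\bigr]\le e^{-5K}.
\]
Let $R$ contain each pair independently with probability $\xi$. Then whp some $J$ in the support of $\nu$ has $|J\cap R|\le(K+\xi\omega)\log n$.
\end{lemma}
\begin{proof}
The variable $Y=\sum_J\nu(J)\one_{J\cap R=\emptyset}(1-\xi)^{-|J|}$ has mean $1$ and second moment at most $e^K$. So $\Pr(Y\ge1/2)\ge e^{-K}/4$. The part of $Y^2$ coming from pairs with overlap above $\omega$ exceeds $e^{-3K}$ with probability at most $e^{-2K}$. Hence, with probability at least $e^{-2K}$, there is a law on the sets $J$ avoiding $R$ under which two independent samples have mean overlap at most $2\omega$.

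Let $F(R)=\min_u\{\sum_{e\in R}u_e+\xi\|u\|^2\}$, where $u$ ranges over the convex hull of the indicator vectors of the support of $\nu$. We have shown that $\Pr(F\le2\xi\omega)\ge e^{-2K}$. If $u$ is the minimizer, then adding $e$ to $R$ increases $F$ by between $0$ and $u_e$. Tensorization of entropy, with the bound $\operatorname{Ent}(e^h)\le\operatorname{Cov}(h,e^h)$ in each coordinate, gives
\[
 \operatorname{Ent}(e^{-sF})\le s^2\,\E[\xi\|u\|^2e^{-sF}]\le s^2\,\E[Fe^{-sF}]\qquad(s>0).
\]
For $\psi(s)=\log\E e^{-sF}$ this says that $(\psi/s+\psi)'\le0$. So $\E F\le-2\psi(1)\le4(K+\xi\omega)$. As $F\ge\min_J|J\cap R|$, Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{tails}
Let $Y$ be a function of a binomial random graph $H$ on at most $n$ vertices, changing by at most $\log^2n$ when an edge is added. Put $V=\sum_{e\notin H}(Y(H+e)-Y(H))^2$. If $v\ge\log^4n$ and $\Pr(Y\ge m)\ge1/\log n$, then for every integer $j\ge1$,
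\[
 \Pr\bigl(Y\le m-j\sqrt v\log n\bigr)\le e^{-j}+n^3\,\Pr(V>v,\ Y\le m).
\]
\end{lemma}
\begin{proof}
Let $h=\frac12\sqrt v\log n$ and $y\le m-2h$. The Efron--Stein inequality, applied to $Y$ truncated to $[y,y+h]$, gives
\[
 h^2\,\Pr(Y\le y)/\log n\le v\,\Pr(Y\le y+2h)+n^2\log^4n\;\Pr(V>v,\ Y\le m).
\]
Now iterate.
\end{proof}

\subsection{The coupling argument}\label{s:couple}

Let $\tG$ be a copy of $\Gnh$. Independently, let $\cA$ contain each $\alpha$-subset of $[n]$ independently with probability $2^{-\binom\alpha2}$. For a graph $H$, let $H^+$ be obtained by resampling all pairs inside independent $\alpha$-sets of $H$. Let $G$ be obtained from $\tG^+$ by deleting all edges inside members of $\cA$.

\begin{lemma}\label{couple}
The pair $(G,\cA)$ is within total variation distance $o(1)$ of $\Gnh$ together with its family of independent $\alpha$-sets.
\end{lemma}
\begin{proof}
Let $H=\Gnh$, and let $\cA(H)$ be its family of independent $\alpha$-sets. By Lemma~\ref{far}(iii), the expected number of pairs of members of $\cA(H)$ with two common vertices is $o(1)$. So whp there are none, and whp $H^+$ has no independent $\alpha$-set. Any such value $(F,\mathcal F)$ of $(H^+,\cA(H))$ has probability at most $2^{-\binom n2-|\mathcal F|\binom\alpha2}$.

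By Janson's inequality, $\Pr(\cA(H)=\emptyset)\le e^{-\mu_\alpha+o(1)}$. The last bound is therefore at most $(1+o(1))\Pr(H_0=F)\Pr(\cA=\mathcal F)$, where $H_0$ is uniform among graphs with no independent $\alpha$-set. Thus $(H^+,\cA(H))$ is within $o(1)$ of the independent pair $(H_0,\cA)$, and hence of $(\tG^+,\cA)$. Finally, $H$ is recovered from $H^+$ by emptying the members of $\cA(H)$.
\end{proof}

From now on we study $\chi(G)$. Write $X=|\cA|$. Whp $X=\mu_\alpha+O(\sqrt{\mu_\alpha}\log n)$, and all but $n^{2\theta-1+o(1)}$ members of $\cA$ are \emph{isolated}, that is, disjoint from the others.

We also need to control the edges added by resampling. For a packing $P$ with classes of size at most $a$, let $\bad(P,H)$ be the largest number of edge-disjoint independent $\alpha$-sets of $H$ that each contain a pair of $E(P)$. This is decreasing in $H$. Whp, for every $P$, at most $\alpha^2\bad(P,\tG)$ pairs of $E(P)$ are edges of $\tG^+$ but not of $\tG$. Suppose that $H$ has edge probability $\frac12-O(n^{-0.4})$. Then Lemma~\ref{far}(iii) gives
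\begin{equation}\label{bad}
 \Pr\bigl(\bad(P,H\setminus E(P))\ge j\bigr)\le n^{o(j)}/j!\le e^{-j}\qquad(j\ge n^\eps).
\end{equation}

\section{Proof of Theorem~\ref{main} for $\theta>2/3$}\label{s:high}

Here $b=\alpha$ and $N=n$. Let $N_t$ count the packings formed by $t$ members of $\cA$, and put
\[
 \Xi(\lambda)=\sum_tN_t\lambda^t,\qquad \Lambda^{\cA}(k)=\max_t\{\log N_t+\ell(t)\},
\]
where $|k-k^*|\le n/\log^4n$. By \eqref{der}, $e^{\ell'(t)}\sim\lambda^*=n^{1-\theta+o(1)}$ for all $t\le2\mu_\alpha$. We have $N_t\le2^X$, and $N_t\ge1$ up to the number of isolated sets. So whp the maximum is attained in $T$, as is the largest term of $\Xi(\lambda)$ for every $\lambda\in I$. By the convexity of $\ell$, it follows that
\begin{equation}\label{dual}
 \Lambda^{\cA}(k)=\sup_{\lambda\in I}\min_{t\in T}\{\log\Xi(\lambda)-t\log\lambda+\ell(t)\}+O(\log n).
\end{equation}

\begin{lemma}\label{highred}
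Whp $\chi(G)$ differs negligibly from the root of $\Lambda^{\cA}$.
\end{lemma}
\begin{proof}
For the lower bound we work in $\Gnh$ itself. Condition on a given packing of $t$ sets of size $\alpha$ being a matching. The event that a given partition of the other vertices is a colouring is decreasing in the edges, while $1/N_t$ is increasing. By Harris's inequality, the number of $k$-colourings with $t$ classes of size $\alpha$, divided by $N_t$, has mean at most $e^{\ell(t)+O(\log^2n)}$. So whp there is no $k$-colouring for any $k$ with $\Lambda^{\cA}(k)<-\log^3n$.

For the upper bound, let $K=n^{1-\theta+10\eta}$, which is negligible. Given $k$ and $t\in T$, choose a uniformly random packing $M\subset\cA$ of size $t$. Then choose a uniformly random partition $P$ of the other vertices with the rounded profile. Let $(M',P')$ be an independent copy, and call the pair \emph{near} if $P$ and $P'$ have more than $\eta k$ big blocks. By Lemma~\ref{far}(ii),
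\[
 \E[\beta^{\ov(P,P')};\text{not near}\mid\cA]\le e^K/2.
\]
For near pairs we have
\[
 N_tW(t)\,\E[2^{\ov(P,P')};\text{near}\mid\cA]=\frac1{N_t}\sum_{M,M'\subset\cA}\E_P\sum_{P'\text{ near}}2^{-|E(P')\setminus E(P)|}.
\]
Average this over $\cA$. By Harris's inequality, conditional on $M\subset\cA$, we may replace the condition $M'\subset\cA$ by the factor $2^{-|M'\setminus M|\binom\alpha2}$. Lemma~\ref{near} then bounds the mean by $\exp(n^{5\eps})$. So whp the expression is at most $n^3\exp(n^{5\eps})$ for all $k$ and $t$.

Take the least $k$ with $\Lambda^{\cA}(k)\ge7K$, and the maximizing $t$. Lemma~\ref{sprinkle} applies with $J=E(P)$, $R=\tG$, $\xi=1/2$ and $\omega=7K\alpha^2$. It gives a partition $M\cup P$ for which $E(P)$ contains at most $j_0=K\log^4n$ edges of $\tG$. By \eqref{bad}, the expected number of such partitions with $\bad(P,\tG)\ge j_0\log^2n$ is at most $e^{8K}n^{2j_0}e^{-j_0\log^2n}=o(1)$. So our partition has negligibly many edges of $G$ inside its classes. Give one end of each of them a new colour.
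\end{proof}

\begin{lemma}\label{trees}
Whp, for all $\lambda\in I$,
\[
 \log\Xi(\lambda)=B_\alpha(n,\lambda)+(X-\mu_\alpha)\log(1+\lambda)+O(n^{\theta-1/2+o(1)}).
\]
\end{lemma}
\begin{proof}
Write $\av\cdot$ for the average over packings weighted by $\lambda^{|M|}$. Since $\Delta=n^{\theta-1+o(1)}$, the Galton--Watson hypertree with $\Po(\Delta)$ edges below each vertex is subcritical. So \eqref{RDE} has a unique solution: the law of the probability $x$ that its root is uncovered. The components of $\alpha$ random vertices in $\cA$ can be coupled to independent such trees, with failure probability $n^{-1+o(1)}$. Hence, with $w=\lambda x_1\cdots x_\alpha$,
\[
 \E\av{|M|}=\mu_\alpha\E\frac w{1+w}+O(\min(1,\lambda)).
\]
The main term equals $\lambda\partial_\lambda B_\alpha$. Indeed, by Poisson summation, the terms involving $\partial_\lambda x$ in the two parts of $B_\alpha$ cancel.

Adding a set to $\cA$ does not change $\av{|M|}-X\lambda/(1+\lambda)$ if the new set is isolated. Otherwise the change is $O(\min(1,\lambda))$ times the size of its component. By the Efron--Stein inequality, this variable has standard deviation at most $\min(1,\lambda)n^{\theta-1/2+o(1)}$. Since $\av{|M|}=\lambda\partial_\lambda\log\Xi$, the lemma follows by integrating against $\mathrm d\lambda/\lambda$.
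\end{proof}

By \eqref{dual} and Lemma~\ref{trees}, whp $\Lambda^{\cA}(k)$ differs negligibly from $\Lambda_n(k)+(1-\theta+o(1))(X-\mu_\alpha)\log n$. The function $\Lambda_n$ has slope $(c_0+o(1))\log^2n$, and is $O(\mu_\alpha\log n)$ at $k^*$, so $k_0$ exists and is unique. By Lemma~\ref{highred}, whp
\[
 \chi(G)=f(n)-\frac{(1-\theta)(X-\mu_\alpha)}{c_0\log n}+o(g(n)).
\]
As $X$ is binomial, this proves Theorem~\ref{main} for $\theta>2/3$. \qed

\section{Counting matchings of $(\alpha-1)$-sets}\label{s:match}

From now on $\theta<2/3$ and $b=a$. In this section we work on $N=n-O(n^{0.7})$ vertices, with $\lambda\in I$, $\mu=\mu_a(N)$ and $\Delta=a\mu/N$. Let $N_t$ count the matchings of size $t$ in $G_{N,1/2}$, and let $\Xi=\Xi(\lambda)=\sum_tN_t\lambda^t$. Put $\bl=\lambda2^{-\binom a2}$ and $\sigma=n^{(1-\theta)/2}$. Define $\rho$ and $t_\lambda$ by
\[
 \rho+\Delta\lambda\rho^a=1,\qquad t_\lambda=\lambda\mu\rho^a=(1-\rho)N/a .
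\]
By \eqref{der}, $\lambda^*=t^*d_a/(n-at^*)^a$. Hence $t_\lambda=(1+O(1/a))t^*$ and $\rho=1-p_0+o(1)$. By Lemma~\ref{profile},
\begin{equation}\label{small}
 \lambda=n^{\zeta-\theta+o(1)}\le n^{-0.016},\qquad \lambda\rho^a=n^{-\theta+o(1)}.
\end{equation}

\subsection{The Bethe formula}

Fix a solution $\nu$ of \eqref{RDE}, let $r_j$ be its $j$th moment, and put $\kappa=\E S=\Delta\lambda r_1^{a-1}$. Let $t_{N,k}$ be the value of $n_a$ in the maximizer for $L(N,k,a)$.

\begin{lemma}\label{expand}
For fixed $j$ we have $r_j=\rho^j+O(n^{-\theta+o(1)})$. If $|k-k^*|\le n^{0.91}$, then
\begin{equation}\label{closed}
 \Lambda_N(k)=L(N,k,a)-\frac{t_{N,k}^2}{2\mu}+O\bigl(n^{1-2\theta+o(1)}+\log^4n\bigr).
\end{equation}
\end{lemma}
\begin{proof}
The $j$th cumulant of $S$ is $\Delta\lambda^jr_j^{a-1}\le\lambda^{j-1}\kappa$. Expanding $1/(1+S)$ about $\kappa$ gives $r_1(1+\kappa)=1+O(\lambda)$. So $r_1=\rho+O(\lambda)$, and then $r_j=\rho^j+O(\lambda)$. The $j$th cumulant is therefore $n^{-(j-1)\theta+o(1)}$, and repeating the argument proves the first assertion.

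The function $x\mapsto N\log(1+\Delta\lambda x^{a-1})-(a-1)\lambda\mu x^a$ is stationary at $x=\rho$. Expanding both logarithms in $B_a$, we thus find
\[
 B_a(N,\lambda)=-N\log\rho-(a-1)t_\lambda-\frac{t_\lambda^2}{2\mu}+O(n^{1-2\theta+o(1)}).
\]
By Stirling's formula, the first two terms equal $\log\E N_t+t\log\lambda+O(\log^2n)$ for $t=\lfloor t_\lambda\rfloor$.

Up to $O(\log^2n)$, the sum $\log\E N_t+\ell(t)$ is the maximum in \eqref{L} for $L(N,k,a)$ under the extra constraint $n_a=t$. By strong concavity,
\begin{equation}\label{concave}
 \log\E N_t+\ell(t)\le L(N,k,a)-(t-t_{N,k})^2/(2n)+O(\log^2n).
\end{equation}
Taking $t=\lfloor t_\lambda\rfloor$ in the definition of $\Lambda_N$ gives the upper bound in \eqref{closed}. For the lower bound take $\lambda=\exp\ell'(t_{N,k})$. Then $t_\lambda=t_{N,k}+O(\log^2n)$, and the minimum over $t$ is attained at $t_{N,k}$ by convexity.
\end{proof}

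In particular $k_0$ exists, and $k_0=k^*+O(n^{o(1)}(n^{1-\theta}+n^\theta))$. The same error bound holds for $t_{N_0,k_0}-t_a$. When $\theta\ge\frac13+\delta$ the error in \eqref{closed} is negligible, so Theorem~\ref{simple} follows from Theorem~\ref{main}.

\subsection{A priori estimates}

We need two variants of $\Xi$. In the \emph{interpolating model} with parameter $s\in[0,1]$, each independent $a$-set is kept with probability $s$, and is then an \emph{item} of weight $\lambda$. In addition, each vertex carries $\Po((1-s)\Delta)$ items consisting of that vertex alone. These have independent weights distributed as $\lambda x_1\cdots x_{a-1}$, with the $x_i$ drawn from $\nu$. Let $\Xi_s$ be the total weight of all families of disjoint items. Thus $\Xi_1=\Xi$ and $\E\log\Xi_0=N\E\log(1+S)$.

In the \emph{soft model}, $H$ is a random graph in which each pair is a non-edge with probability $q\in[\frac12,\frac12+n^{-0.4}]$. Let $w_e=1/q$ if $e$ is a non-edge and $w_e=n^{-10}/q$ otherwise, and put $w(\pi)=\prod_{e\in E(\pi)}w_e$. Let $\tXi=\sum_M\bl^{|M|}w(M)$, the sum being over \emph{all} packings of $a$-sets. The ratio of $\tXi$ to the part coming from matchings is at most
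\begin{equation}\label{softhard}
 \exp\Bigl(\bl\sum_{A\text{ not independent}}w(A)\Bigr),
\end{equation}
and the exponent has mean $o(1)$. This remains true with $n^{-9}$ in place of $n^{-10}$.

We use Harris's inequality in the following form. Let $w_0$ be a product of factors $w_e$. Tilting by $w_0$ leaves the edges independent, and $1/\tXi$ is increasing. So for every decreasing $F\ge0$,
\begin{equation}\label{harris}
 \E[w_0F/\tXi^j]\le\E[w_0/\tXi^j]\cdot\E[w_0F]/\E[w_0].
\end{equation}
If $F$ is itself a product of factors $w_e$, of which $r$ repeat an earlier factor or a factor of $w_0$, then the last ratio is at most $2q^{-r}$.

In either model, $\av\cdot$ denotes the average over independent configurations $M_1,M_2,\dots$, chosen with probability proportional to weight. A vertex is \emph{free} in a configuration if it is not covered. For a set $J$ of indices, let $R_J$ be the proportion of vertices that are free in all $M_i$ with $i\in J$.

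\begin{lemma}\label{apriori}
Fix $j$. In either model, outside an event of $\E\av\cdot$-probability $\exp(-n^{0.9})$, we have $R_{[j]}=\rho^j+O(n^{-c})$. In the soft model we may also require that the number of classes of $M_1$, and the number of these that are independent, are both $(1+O(n^{-c}))t_\lambda$.
\end{lemma}
\begin{proof}
Put $s=1$ in the soft model. Write $Z$ for the partition function, and $h=(1-s)\kappa$. A configuration with $t$ sets of size $a$ and $t'$ single vertices has expected weight $(1+o(1))(s\bl)^th^{t'}$. Consider the probability measure proportional to $(s\bl)^th^{t'}$. The ratio of the masses of $t+1$ and $t$ is
\[
 \frac{s\lambda\,\mu_a(N-at)}{(t+1)(1+h)^a}.
\]
Given $t$, the number $t'$ is binomial, and the free set is uniform given its size. So the proportion of free vertices has Gaussian tails, on the scale $n^{-1/2+o(1)}$, about the root of $x(1+h)+s\Delta\lambda x^a=1$. By Lemma~\ref{expand} this root is $\rho+O(n^{-\theta+o(1)})$. Let $\varphi_i$ be the indicator vector of the free set of $M_i$, minus $\rho$. For two independent samples from this measure, the event $|\varphi_1\cdot\varphi_2|>\frac12n^{0.999}$ has probability at most $\exp(-n^{0.997})$.

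Now consider $\E Z^2$. Given $M_1$, each item of $M_2$ contributes a correlation factor. For an $a$-set $A$ this is at most $2^{\ov(A,M_1)}$, with an extra $1/s$ if $A\in M_1$. For a single vertex used in both configurations it is at most $1+\lambda/h$. Write each factor as $1$ plus an excess, and expand the product. By Lemma~\ref{far}(iii), the total expected weight of all possible items, each multiplied by its excess, is at most $2\lambda n$. Hence $\E Z^2\le2e^{2\lambda n}(\E Z)^2$.

The terms with more than $n^{0.998}$ excess factors contribute at most $2\exp(2e\lambda n-n^{0.998})(\E Z)^2$. In the other terms, removing the items with an excess factor changes $\varphi_1\cdot\varphi_2$ by $o(n^{0.999})$. Therefore
\[
 \E[Z^2p]\le\exp(-n^{0.996})(\E Z)^2,\qquad\text{where } p=\av{\one\{|\varphi_1\cdot\varphi_2|>n^{0.999}\}}.
\]
By the Paley--Zygmund inequality, $\Pr(Z\ge\E Z/2)\ge\exp(-n^{0.985})$. We may ignore the event, of probability at most $e^{-n}$, that a vertex carries more than $n$ single-vertex items. Then changing the data at one vertex changes $\log Z$ by $O(\log^2n)$. By Azuma's inequality, $Z\ge\exp(-n^{0.995})\E Z$ with probability $1-\exp(-n^{0.98})$. So $p\le\exp(-n^{0.99})$ with probability $1-\exp(-n^{0.97})$.

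Fix a vector $v\in[0,1]^N$, and let $p'$ be the $\av\cdot$-probability that $\varphi_1\cdot v\ge2n^{0.9995}$. Conditional on this event, the mean of $\varphi_1$ has squared norm at least $4n^{0.999}$. This squared norm is also at most $n^{0.999}+np/p'^2$, so $p'\le\sqrt{np}$. The same holds for $-v$. Take $v$ to be the indicator of the vertices free in $M_2,\dots,M_j$, and use induction on $j$. This proves the claim about $R_{[j]}$.

In the soft model, the case $j=1$ gives the number of classes. Configurations containing more than $n^{0.996}$ edges have expected weight at most $2n^{-n^{0.996}}\E Z$, as one sees on replacing $n^{-10}$ by $n^{-9}$. This proves the last claim.
\end{proof}

\subsection{The mean}

\begin{lemma}\label{bethe}
$\E\log\Xi=B_a(N,\lambda)+O(n^{\zeta+o(1)})$.
\end{lemma}
\begin{proof}
We work in the interpolating model, uniformly in $s$. Let $A$ be a uniformly random $a$-set, and put $W_A=\lambda\av{\one\{A\text{ is free}\}}$. By Lemma~\ref{apriori}, $\E W_A^j=n^{-j\theta+o(1)}$ for each fixed $j$. So $W_A\le n^{-\theta+o(1)}$ with probability $1-n^{-10}$.

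To condition on $A$ being independent, we delete the edges inside $A$. This may create $\upsilon$ other items, all of which meet $A$. By Lemma~\ref{far}(iii), $\E\upsilon\le n^{\theta-1+o(1)}$. These items multiply the partition function by at most $(1+\lambda)^\upsilon$, and do not affect configurations that contain $A$. Ignoring them changes the probability of any event that involves boundedly many configurations and implies $A\in M_1$ by $O(W_A\min(1,\lambda\upsilon))$. We have
\begin{equation}\label{side}
 \Delta\,\E[W_A\min(1,\lambda\upsilon)]\le n^{\zeta-1+o(1)}.
\end{equation}

Put $\delta_J=R_J-r_{|J|}$ and $e_j=(\E\av{\delta_{[j]}^2})^{1/2}$. We claim that, for fixed $j$,
\begin{equation}\label{ej}
 e_j^2\le n^{\zeta-1+o(1)}.
\end{equation}
The difference $R_{[j]\setminus\{1\}}-R_{[j]}$ is the probability that a random vertex $v$ is covered in $M_1$ and free in $M_2,\dots,M_j$. Sum over the item covering $v$. Let $W$ be its weight times the probability that its vertices are free. Adding this item multiplies the partition function by $1+W$, so each of the $j$ configurations contributes a factor $(1+W)^{-1}$. Expand $(1+W)^{-j}$, and represent each factor $W$ by a further configuration. As $W\le\lambda$, we may stop after $200$ terms. Using \eqref{side}, we obtain
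\begin{multline*}
 \E\bigl\langle\delta_{[j]}(R_{[j]\setminus\{1\}}-R_{[j]})\bigr\rangle\\
 =\Delta\sum_{m=0}^{200}\binom{-j}m\lambda^{m+1}\,\E\Bigl\langle\delta_{[j]}R_{[j+m]}\bigl(sR_{J_m}^{a-1}+(1-s)r_{m+1}^{a-1}\bigr)\Bigr\rangle+O(n^{\zeta-1+o(1)}),
\end{multline*}
where $J_m=\{1,j+1,\dots,j+m\}$. The error also covers the effect of sampling without replacement, and the change $O(a/n)$ in $\delta_{[j]}$ when the item is added to $M_1$. The same expansion in \eqref{RDE} gives
\[
 r_{j-1}-r_j=\E\frac S{(1+S)^j}=\Delta\sum_{m=0}^{200}\binom{-j}m\lambda^{m+1}r_{j+m}r_{m+1}^{a-1}+O(1/n).
\]
Multiply this by $\E\av{\delta_{[j]}}$ and subtract. On the event of Lemma~\ref{apriori}, the $m$th term is a function of the $R_J$ with Lipschitz constant $n^{-m\theta+o(1)}$. Hence
\begin{multline*}
 (1+\kappa)e_j^2+s\Delta\lambda\,\E\bigl\langle\delta_{[j]}R_{[j]}(R_{\{1\}}^{a-1}-r_1^{a-1})\bigr\rangle\\
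 \le e_je_{j-1}+n^{-\theta+o(1)}e_j\max_{i\le j+200}e_i+n^{\zeta-1+o(1)},
\end{multline*}
where $e_0=0$. The second term on the left is non-negative for $j=1$, and is $O(n^{o(1)}e_je_1+1/n)$ in general. By induction on $j$,
\[
 e_j\le n^{-\theta+o(1)}\max_{i\le j+200}e_i+n^{(\zeta-1)/2+o(1)}.
\]
Ten iterations give \eqref{ej}.

Now differentiate in $s$. Using \eqref{side} again, and $N\Delta=a\mu$,
\[
 \frac{\mathrm d}{\mathrm ds}\E\log\Xi_s=\mu\sum_{m=1}^{200}\frac{(-1)^{m-1}\lambda^m}m\,\E\bigl\langle R_{[m]}^a-aR_{[m]}r_m^{a-1}\bigr\rangle+O(n^{\zeta+o(1)}).
\]
The function $R^a-aRr_m^{a-1}$ is stationary at $R=r_m$. So, by \eqref{ej}, the derivative is $-(a-1)\mu\,\E\log(1+\lambda x_1\cdots x_a)+O(n^{\zeta+o(1)})$. Integrate from $0$ to $1$.
\end{proof}

\subsection{The fluctuations}

We now use the soft model. Put $\omega_0=\binom a2t_\lambda^2/\mu=\sigma^2n^{o(1)}$.

\begin{lemma}\label{common}
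If $n^{1/4}\le h\le n^{0.6}$, then $\ov(M_1,M_2)\le(1+n^{-c})\omega_0+n^{0.006}h$ outside an event of $\E\av\cdot$-probability $e^{-h}$.
\end{lemma}
\begin{proof}
Let $j=\lceil n^{0.005}h\rceil$. Count ordered $j$-tuples of common classes on the event that $R_{\{1,2\}}=\rho^2+O(n^{-c})$. Removing these classes preserves this estimate. Apply \eqref{harris}, with $w_0$ the weight of the remaining classes. The expected number of tuples is at most
\[
 2\bigl(\lambda^2\mu(\rho^2+O(n^{-c}))^a\bigr)^j\le\bigl((1+n^{-c})t_\lambda^2/\mu\bigr)^j.
\]
So, with a smaller $c$, the probability that $|M_1\cap M_2|>(1+n^{-c})t_\lambda^2/\mu+j$ is at most $e^{-2h}$.

Let $Y$ be the number of classes in $M_2\setminus M_1$ containing a pair of $E(M_1)$. Expand $e^Y$ as a sum over sets of such classes, and apply \eqref{harris} in the same way. By Lemma~\ref{far}(iii), $\E\av{e^Y}\le\exp(n^{\zeta+o(1)})$. Since $\zeta<1/4$, we have $Y\le3h$ outside an event of probability $e^{-2h}$.
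\end{proof}

We next use the deletion method~\cite{JR}. Let $r=\lfloor n^{0.1}/a\rfloor$. Suppose that deleting any $ar$ vertices from $H$ leaves more than $(1+n^{-0.01})\mu$ independent $a$-sets. Then the number of $r$-tuples of disjoint independent $a$-sets exceeds its mean by a factor $\exp(n^c)$. So, with probability $1-\exp(-n^c)$, some such deletion leaves at most $(1+n^{-0.01})\mu$ of these sets. Let $\Gamma$ be the set of pairs that the remaining sets cover.

Call a random packing $\pi$ \emph{flat} if it has on average at least $(1-n^{-c})t_\lambda$ independent classes of size $a$, and two independent copies have mean overlap at most $(1+n^{-c})\omega_0$. Its marginals $u_e=\Pr(e\in E(\pi))$ then satisfy
\begin{equation}\label{flat}
 \Bigl\|u-\frac{t_\lambda}\mu\one_\Gamma\Bigr\|^2=\|u\|^2-\frac{2t_\lambda}\mu\sum_{e\in\Gamma}u_e+\frac{t_\lambda^2}{\mu^2}|\Gamma|\le\sigma^2n^{-c},
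\end{equation}
since the bounds on the three terms cancel to leading order.

Suppose that $\pi$ is drawn from a partition function with weights proportional to $w(\pi)$. Adding the edge $e$ changes the logarithm of this partition function by $\log(1-(1-n^{-10})u_e)$. This is $O(\log n)$ always, and is close to $-u_e$ when $u_e$ is small. So \eqref{flat} gives the following.
\begin{equation}\label{grad}
 \text{If $\pi$ is flat, the vector of these changes is within $\sigma n^{-c}$ of $-(t_\lambda/\mu)\one_\Gamma$ in norm.}
\end{equation}
By Lemmas~\ref{apriori} and~\ref{common}, $M_1$ is flat with probability $1-\exp(-n^c)$.

\begin{lemma}\label{fluct}
Let $X_a$ be the number of independent $a$-sets in $G_{N,1/2}$. For any given $\lambda\in I$, whp
\[
 \log\Xi(\lambda)=\E\log\Xi(\lambda)+\frac{t_\lambda}\mu(X_a-\mu)+O(\sigma n^{-c}).
\]
Whp this also holds for all $\lambda$ with $|\lambda/\lambda^*-1|\le n^{-0.02}$ simultaneously.
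\end{lemma}
\begin{proof}
By \eqref{softhard} we may use $\tXi$ with $q=1/2$. Let $X_e$ count the independent $a$-sets containing the pair $e$. By Lemma~\ref{far}(iii), $\E\sum_eX_e^2\le(1+n^{-c})\binom a2\mu$. So the calculation \eqref{flat} holds in expectation with $(X_e)$ in place of $\one_\Gamma$. By \eqref{grad} and the Efron--Stein inequality, $\log\tXi-(t_\lambda/\mu)X_a$ has variance at most $\sigma^2n^{-c}$.

For the second assertion, apply Lemma~\ref{tails} to $\pm(\log\tXi(\lambda)-\log\tXi(\lambda^*))$ at its median. By \eqref{grad}, this difference is within $\sigma n^{-c}$ of its mean with probability $1-\exp(-n^c)$. As $\log\tXi$ is $n$-Lipschitz in $\log\lambda$, a union bound over $n$ values of $\lambda$ suffices.
\end{proof}

\section{Proof of Theorem~\ref{main} for $\theta<2/3$}\label{s:low}

Condition on a typical $\cA$, as described in \S\ref{s:couple}. Let $V_0$ be the set of vertices lying in no member of $\cA$, and put $N=|V_0|$. The quantities $N_t$, $\Xi$ and $X_a$ now refer to $\tG[V_0]$. Fix an integer $k$ with $|k-k^*|\le n^{0.91}$. Note that $n^{2\theta-1}$, $n^\zeta$ and $\sigma n^{-c}$ are all negligible.

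\subsection{The lower bound}

Let $X'$ be the number of isolated members of $\cA$.

\begin{lemma}\label{lower}
Whp, if $\chi(G)\le X'+k$, then $\log N_t+\ell(t)\ge-n^{2\theta-1+o(1)}-n^{3\eps}$ for some $t$ with $|t-t^*|\le n^{0.96}$.
\end{lemma}
\begin{proof}
Discard the vertices of the non-isolated members of $\cA$, and take a colouring of what remains with exactly $X'+k$ classes. Let $M$ be its set of classes of size $a$ inside $V_0$, and put $t=|M|$. The restriction to $V_0$ is an $a$-bounded colouring of $\tG[V_0]$ with at most $k^*+2n^{0.91}$ classes, exactly $t$ of which have size $a$. By the first moment method, whp it has at least $k^*-2n^{0.91}$ classes. By \eqref{concave}, whp it then has $|t-t^*|\le n^{0.96}$.

Fix such a $t$, and put $\lambda=e^{\ell'(t)}$. We bound the expected number of ways to complete a given $M$. We require the classes to be independent only in $\tG$ with the members of $\cA$ emptied, which is a subgraph of $G$.

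Suppose that $j$ isolated sets are not used as classes, and let $U$ be their union. By Lemma~\ref{far}(iii), the expected number of independent $a$-sets containing a random vertex of $U$ and avoiding the classes chosen so far is at most
\[
 (1+o(1))\Delta\rho^{a-1}+n^{o(1)}=(1+o(1))\frac{1-\rho}{\rho\lambda}.
\]
Suppose that $t'$ classes of size $a$ meet $U$. By Lemma~\ref{far}(ii) and \eqref{der}, the expected number of choices for the classes of size less than $a$ is at most
\[
 \exp\bigl(\ell(t)+2n^{2\eps}\bigr)\bigl((1+o(1))\lambda\bigr)^{t'}n^{(\theta-\zeta-1+o(1))j}.
\]
The $t'$ classes contain distinct vertices of $U$. By the AM--GM inequality, summing over them gives a factor at most $(1/\rho+o(1))^{\alpha j}=n^{(\zeta+o(1))j}$. There are at most $X^j/j!$ choices for $U$. Summing over $j$, the expected number of completions is at most $\exp(\ell(t)+2n^{2\eps}+n^{2\theta-1+o(1)})$.

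By Harris's inequality, as in Lemma~\ref{highred}, this also bounds the mean of the number of colourings divided by $N_t$. Apply Markov's inequality for each $t$.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{upper}
Fix $\lambda\in I$ and let $\gamma=\min_{t\in T}e^{\ell(t)}\lambda^{-t}$. Suppose that $\E\log(\gamma\Xi)\ge-\sqrt n$. For a small enough $c>0$, whp the inequality $\log(\gamma\Xi)\ge\sigma n^{-c}$ implies that $\chi(G[V_0])\le k+\sigma n^{-c}$.
\end{lemma}
\begin{proof}
Write $\tG=H\cup R$, where $H$ and $R$ are independent and $R$ has edge probability $\xi=n^{-0.49}$. Then $H$ has non-edge probability $q$ with $2q=1/(1-\xi)$. We first count colourings of $H$, where there is entropy to spare, and then add $R$.

Use the soft model on $H[V_0]$. For a packing $M$ of $a$-sets with $|M|\in T$, let $P$ be a uniformly random partition of its free set with the rounded profile, and write $\pi=M\cup P$. Define
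\[
 Z=\sum_{|M|\in T}\bl^{|M|}w(M)\,\E_Pw(P).
\]
We write $Z[F]$ and $Z^2[F]$ for the sums defining $Z$ and $Z^2$, with an extra factor $F(\pi)$ or $F(\pi,\pi')$. Let $K=n^{6\eps}$.

Since $\E[\Xi\mid H]\le\tXi$, Markov's inequality gives $\Pr(\tXi\le e^{-h}\Xi)\le e^{-h}$. Together with Azuma's inequality for $\log\Xi$, this shows that the event $\mathcal G=\{\gamma\tXi\ge\exp(-n^{0.505})\}$ has probability $1-\exp(-n^c)$.

\medskip\noindent\emph{Step 1: pairs of partitions.}
Call $(\pi,\pi')$ \emph{near} if more than $\eta k$ of its big blocks involve a class of $P$ or $P'$, and \emph{far} otherwise. Put
\[
 \ov'=\ov(\pi,\pi')-\ov(M,M')=\ov(P',\pi)+\ov(P,M').
\]
Apply \eqref{harris} with $w_0=w(M)w(M')$, and then apply Lemma~\ref{far}(ii), first to $P'$ and then to $P$. By \eqref{small}, the second term in that lemma is at most $1$. So for any $F\ge0$ depending only on $(M,M')$,
\begin{equation}\label{Z1}
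 \E\bigl[Z^2[\one_{\rm far}\,e^{\ov'/\alpha^2}F]/\tXi^2\bigr]\le e^{K}\,\E\av F.
\end{equation}
With Lemma~\ref{common}, this gives, for $n^{1/4}\le h\le n^{0.55}$,
\begin{equation}\label{Z2}
 \E\bigl[Z^2[\text{far},\ \ov(\pi,\pi')>(1+n^{-c})\omega_0+n^{0.01}h]/\tXi^2\bigr]\le e^{-h}.
\end{equation}
For near pairs, apply \eqref{harris} with $w_0=w(M)$. The coefficient of $w(\pi')$ in $Z$ is
\[
 \lambda^{|M'|}2^{-|E(\pi')|}/W(|M'|)\le e^{O(\log^4n)}\gamma^{-1}2^{-|E(\pi')|}.
\]
So Lemma~\ref{near} gives
\begin{equation}\label{Z3}
 \E\bigl[Z^2[\one_{\rm near}(2q)^{\ov(\pi,\pi')}]/\tXi\bigr]\le e^K/\gamma .
\end{equation}
A near pair has $(2q)^{\ov(\pi,\pi')}\ge\exp(n^{0.509})$. Consequently
\begin{equation}\label{Z4}
 \E\bigl[\one_{\mathcal G}\,Z^2[\text{near}]/\tXi^2\bigr]\le\exp(-\sqrt n).
\end{equation}

\medskip\noindent\emph{Step 2: the first moment.}
Let $\tXi_P$ be the value of $\tXi$ after the edges in $E(P)$ are deleted. Keeping only the event that $E(P)$ contains no edge, we see that
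\[
 \E[\one_{\mathcal G}Z/\tXi]\ge\E\bigl\langle\one_{\mathcal G}\one_{|M|\in T}\,\E_P[\tXi/\tXi_P]\bigr\rangle.
\]
Split each packing counted by $\tXi_P$ into the classes that contain a pair of $E(P)$ and the rest, which form a packing $M'$. Applying \eqref{harris} with $w_0=w(M)w(M')$ gives
\[
 \E\bigl\langle\one_{|M|\in T}\,\E_P[\tXi_P/\tXi]\bigr\rangle\le2\,\E\Bigl\langle\one_{|M|\in T}\,\E_P\exp\Bigl(\bl\sum_A2^{\ov(A,\pi)}\Bigr)\Bigr\rangle.
\]
Here $A$ ranges over the $a$-sets that are free in $M'$ and contain a pair of $E(P)$. By Lemma~\ref{far}(iii), the exponent is always at most $n^{\zeta+o(1)}$. It is $n^{o(1)}$ if $M'$ satisfies the conclusion of Lemma~\ref{apriori}. So the right side is $\exp(n^{o(1)})$, and the Cauchy--Schwarz inequality gives $\E[\one_{\mathcal G}Z/\tXi]\ge\exp(-n^{o(1)})$.

Put $Y=\log(\tXi/Z)$. By \eqref{Z1}, \eqref{Z4} and the Paley--Zygmund inequality,
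\begin{equation}\label{rare}
 \Pr(Y\le K)\ge e^{-2K}.
\end{equation}

\medskip\noindent\emph{Step 3: concentration.}
We claim that, outside an event of probability $\exp(-n^c)$, the inequality $Y\le\sigma$ implies that a partition drawn from $Z$ is flat. The bound on its overlap follows by Markov's inequality from \eqref{Z4} and \eqref{Z2}, with $h=3\sigma+n^{1/4}$. The bound on its number of independent classes follows from Lemma~\ref{apriori}, since \eqref{harris} gives $\E[Z[F]/\tXi]\le2\E\av F$ whenever $F\ge0$ depends only on $M$ and on the edges in $E(M)$.

When this partition and $M_1$ are both flat, \eqref{grad} applies to both $Z$ and $\tXi$. Their gradients cancel, and $\sum_{e\notin H}(Y(H+e)-Y(H))^2\le\sigma^2n^{-c_1}$. Here $c_1$ is a constant, which we may take below $0.01$, and neither $c_1$ nor the exceptional probability depends on $\eps$.

Put $K_1=\sigma n^{-c_1/4}$. If $\Pr(Y\ge K_1)\ge1/\log n$, then for small enough $\eps$ Lemma~\ref{tails} with $j=\lceil3K\rceil$ contradicts \eqref{rare}. So whp
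\begin{equation}\label{Zbig}
 Z\ge e^{-K_1}\tXi.
\end{equation}

\medskip\noindent\emph{Step 4: adding the remaining edges.}
By \eqref{harris} and \eqref{bad}, the partitions with $\bad(\pi,H)\ge2K_1$ contribute at most $2e^{-2K_1}$ to $\E[Z/\tXi]$. If we replace $n^{-10}$ by $n^{-9}$ in $Z$, then by \eqref{harris} and \eqref{softhard} the result is whp at most $n\tXi$. So the partitions containing at least $2K_1$ edges of $H$ contribute at most $n^{1-2K_1}\tXi$ to $Z$. By \eqref{Zbig}, whp these two kinds of partition make up less than half of $Z$. Let $\nu$ be the law of $E(\pi)$ when $\pi$ is drawn from the rest of $Z$.

We check the hypotheses of Lemma~\ref{sprinkle}, with $K_1$ in place of $K$ and $\omega=2\omega_0+n^{0.54}$. Since $\theta\ge0.1$, we have $\xi\omega\le\sigma n^{-0.03}=o(K_1)$. So it suffices to check the second hypothesis. For far pairs it follows whp from \eqref{Zbig} and \eqref{Z2} with $h=n^{0.53}$, because $(2q)^{\ov(\pi,\pi')}\le\exp(n^{0.52})$ always. By \eqref{Z3} and \eqref{Zbig}, whp the near pairs contribute at most
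\[
 \frac{ne^{K+2K_1}}{\gamma\tXi}\le\frac{n^2e^{K+2K_1}}{\gamma\Xi}.
\]
This is at most $e^{-6K_1}$ if $\log(\gamma\Xi)\ge9K_1$.

Lemma~\ref{sprinkle} now gives a partition $\pi$ of $V_0$ into $k$ classes containing $O(K_1\log n)$ edges of $\tG$, with $\bad(\pi,\tG)\le\bad(\pi,H)\le2K_1$. Its classes thus contain $O(K_1\log^2n)$ edges of $G$. Give one end of each of these a new colour.
\end{proof}

\subsection{Completing the proof}

It remains to pass from $N_0$ to $N$. Adding a vertex $v$ increases $\E\log\Xi$ by $-\E\log\av{\one\{v\text{ is free}\}}$. The probability inside the logarithm is at least $e^{-O(\log^2n)}$. By Lemma~\ref{apriori}, its first two moments are $\rho+O(n^{-c})$ and $\rho^2+O(n^{-c})$. So the increase is $-\log\rho+o(1)$, and adding $\alpha$ vertices increases $\E\log\Xi$ by $(\zeta+o(1))\log n$. By \eqref{der}, increasing $(N,k)$ by $(\alpha,1)$ changes $\ell(t)$ by $(\theta-\zeta-1+o(1))\log n$, uniformly for $t\in T$.

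Fix a real $y$, and take $k=\lfloor f(n)+yg(n)\rfloor-X$. With $j=X-\mu_\alpha$, we have $k=k_0-j+yg(n)+O(1)$, and $N$ differs negligibly from $N_0-\alpha j$. By Lemma~\ref{bethe} and the estimates just made,
\[
 \Lambda_N(k)=(1-\theta+o(1))\,j\log n+(y+o(1))\,c_0\,g(n)\log^2n .
\]
Define
\[
 U=\frac{(1-\theta)(X-\mu_\alpha)\log n+(t_a/\mu_a)(X_a-\mu_a(N))}{c_0\,g(n)\log^2n}.
\]
Apply Lemma~\ref{upper} with a value of $\lambda$ attaining $\Lambda_N(k)$ up to $1$, and use Lemmas~\ref{bethe} and~\ref{fluct}. Since $\chi(G)\le X+\chi(G[V_0])$, whp
\[
 y+U>o(1)\quad\text{implies}\quad\chi(G)\le f(n)+(y+o(1))g(n).
\]
Conversely, let $t$ be as in Lemma~\ref{lower} and put $\lambda=e^{\ell'(t)}$, so that $|\lambda/\lambda^*-1|\le n^{-0.02}$. By convexity,
\[
 \log N_t+\ell(t)\le\log\Xi(\lambda)+\min_{t'\in T}\{\ell(t')-t'\log\lambda\}.
\]
So, by Lemmas~\ref{bethe} and~\ref{fluct} again, whp
\[
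 y+U<-o(1)\quad\text{implies}\quad\chi(G)\ge f(n)+(y-o(1))g(n).
\]
Finally, $X$ is binomial. Given $\cA$, Lemma~\ref{far}(iii) shows that $X_a$ has variance $(1+o(1))\mu_a(N)$. By the Stein--Chen method~\cite[\S6.2]{JLR}, $X_a$ is then within total variation distance $o(1)$ of $\Po(\mu_a(N))$. Hence $U\dto N(0,1)$. This completes the proof of Theorem~\ref{main}, and so of Theorem~\ref{simple}. \qed

\section{Appendix: the remaining values of $n$}\label{s:rest}

This section is informal, and nothing in it is used above.

The exclusion of $\theta=2/3$ appears to be an artefact of the proof. At that point the entropy $n^{2\theta-1}$ of the choice of $\alpha$-sets, the correction $n^{1-\theta}$ coming from the $a$-sets, and the width $g(n)$ are all $n^{1/3+o(1)}$. Each of our two arguments computes one of the first two quantities and discards the other.

The condition $\theta\ge0.1$ is used mainly to ensure that $\zeta<\theta$, so that $\lambda$ is small. Heckel and Panagiotou~\cite{HP} found that the optimal profile changes character near $\theta=0.029$. Below this value there should be too few disjoint independent $a$-sets, and we expect a different formula for $f$, governed by the size of a largest matching. Near $\theta=0$ and $\theta=1$, finding this size resembles finding the independence number of a random graph of bounded average degree, as noted in~\cite{HR}. It would be needed to within its own fluctuations.

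\end{document}
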